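\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\St{\mathbb{S}}
\def\kk{\Bbbk}
\def\Fil{\mathcal{F}}
\def\m{\mathfrak{m}}
\def\K{\mathbf{K}}
\def\BP#1{BP\langle#1\rangle}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\bar#1{\overline{#1}}
\def\hat#1{\widehat{#1}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Frobenius lifts and $E_\infty$ structures]
{Frobenius lifts on Lubin--Tate space and $E_\infty$ structures on
Johnson--Wilson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $E_\infty$ structures on uncompleted Johnson--Wilson spectra. At every
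prime and for every $n\geq2$ we construct an $E_\infty$ form of $E(n)$, and we
show that the standard product on $E(n)$ is never $E_\infty$. Using the recent
solution of Chai's conjecture, we identify the underlying spectrum of our form
with $E(n)$. We also construct an $E_\infty$ form of $\BP2$ at every prime, and
prove that $\BP3$ has none at odd primes. The existence results come from
coordinates on Lubin--Tate space in which the canonical Frobenius lift is
algebraic.
\end{abstract}
\maketitle

\section*{Introduction}

Many constructions with a ring spectrum require its product to be commutative up
to coherent homotopy. Baker and Richter~\cite{BR} proved that $KU$, $KO$ and the
Adams summand $E(1)$ have unique $E_\infty$ structures, and that the same holds
for the $I_n$-adic completion $\hat{E(n)}$ of every Johnson--Wilson spectrum.
They left open whether the completion can be removed when $n\geq2$. We answer
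this question at all primes and all heights.

The answer depends on which product is meant. A \emph{form} of $E(n)$ is a
homotopy commutative ring spectrum $E$ with a ring map $BP\to E$ that induces an
isomorphism
\[
\Z_{(p)}[v_1,\ldots,v_{n-1},v_n^{\pm1}]\cong E_*.
\]
Forms of $\BP n$ are defined in the same way, using $\Z_{(p)}[v_1,\ldots,v_n]$.
In the \emph{standard} form, $v_k$ maps to zero for $k>n$.

\begin{ThmA}
Let $p$ be a prime and let $n\geq2$.
\begin{enumerate}
\item[(a)] There is an $E_\infty$ form of $E(n)$ with $K(n)$-localization
$\hat{E(n)}$. In fact there are $2^{\aleph_0}$ inequivalent ones.
\item[(b)] The standard product on $E(n)$, for either the Hazewinkel or the Araki
generators, does not refine to an $E_\infty$ structure.
\item[(c)] The forms in \textup{(a)} are equivalent to $E(n)$ as spectra. Thus the
spectrum $E(n)$ admits an $E_\infty$ structure.
\end{enumerate}
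\end{ThmA}

Part (c) uses Chai's conjecture on invariant ideals in the Lubin--Tate ring,
which is proved in the recent preprints~\cite{OAI,Ma}. Nothing else in this paper
depends on them.

The closest earlier results are these. Lawson~\cite{Law:displays} gave an
$E_\infty$ structure to the completion of $E(n)$ at $(p,v_1)$. Lawson and
Naumann~\cite{LN} observed that an arithmetic existence problem at height one
then remains. For $\BP2$ they reduced everything to the question of whether a
certain subring is closed under a power operation, and they solved this at $p=2$
using elliptic curves. Hill and Lawson~\cite{HL} treated $p=3$ using a Shimura
curve. As far as we know, these two examples gave the only $E_\infty$ forms of
$E(n)$ with $n\geq2$. Hahn and Wilson~\cite{HW} constructed $E_3$ forms of every
$\BP n$. On the other hand, Lawson~\cite{Law:BP} for $p=2$ and Senger~\cite{Sen}
for odd $p$ proved that $\BP n$ is not $E_\infty$ when $n\geq4$. Senger asked
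about the two remaining heights~\cite[Questions 1.5 and 1.6]{Sen}.

\begin{ThmB}
At every prime there is an $E_\infty$ form of $\BP2$. At odd primes there is no
$E_\infty$ form of $\BP3$.
\end{ThmB}

The underlying spectra of these forms do not depend on the form~\cite{Lee}.
Together with the earlier results, Theorem B shows that for odd $p$ an $E_\infty$
form of $\BP n$ exists if and only if $n\leq2$. The case of $\BP3$ at $p=2$ is the
only one left, and we do not settle it.

Our construction needs no global family of abelian varieties. The key point is
that the canonical Frobenius lift is finitely determined modulo each power of
$p$, in the sense familiar from singularity theory. We can therefore make it
algebraic by a change of coordinates; this is Theorem~\ref{thm:algebraize}. The
passage from there to spectra follows the chromatic gluing strategy
of~\cite{Beh,LN}.

\subsection*{Notation and tools}
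We fix a prime $p$ and an integer $n\geq2$. The $v_i$ are the Hazewinkel
generators, which agree with Araki's modulo $p$. We put $v_0=p$,
$I_h=(v_0,\ldots,v_{h-1})$ and $m_i=(p^i-1)/(p-1)$, so that $|v_i|=m_i|v_1|$.
Graded rings are completed degreewise, and $\Z_p\langle\cdots\rangle$ is the
$p$-adic completion of $\Z_p[\cdots]$. We write $\kk=\F_{p^n}$ and $W=W(\kk)$.
The following standard facts will be used.
\begin{itemize}
\item
On $\pi_0$ of a $K(1)$-local $E_\infty$ ring there is a natural operation $\delta$
such that $\psi(f)=f^p+p\,\delta(f)$ is a ring endomorphism. The $p$-adic
$K$-homology of the free $K(1)$-local $E_\infty$ ring on a class $x$ of degree
zero is the completed polynomial algebra on $x,\delta x,\delta^2x,\ldots$;
see~\cite{Hop}.
\item
The Lubin--Tate spectrum $E_n$ of the Honda formal group over $\kk$ is an
$E_\infty$ ring~\cite{GH}, and its power operations classify quotients by finite
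subgroups~\cite[\S12]{AHS}. In particular, over
\[
\hat S=\pi_0L_{K(1)}E_n=W[[u_1,\ldots,u_{n-1}]][u_1^{-1}]^\wedge_p
\]
the universal deformation $\G$, viewed as a $p$-divisible group, has an isogeny
$\G\to\psi^*\G$ that lifts the relative Frobenius; see~\cite[\S2]{LN}.
\item
\'Etale algebras over $\pi_0$ of an $E_\infty$ ring lift uniquely to $E_\infty$
algebras, and the space of algebra maps out of such a lift is the set of algebra
maps on $\pi_0$~\cite[\S7.5]{Lur}.
\end{itemize}

\section{The canonical Frobenius lift}\label{sec:lift}

We start from the following consequence of Lurie's realization theorem.

\begin{thm}[{Lawson \cite[Corollary 4.2, Theorem 5.2, Example 5.4]{Law:displays}}]
Over $R=W[u_1,\ldots,u_{n-1}]^\wedge_{(p,u_1)}$ there is a one-dimensional
$p$-divisible group $\G$ of height $n$ which is a universal deformation at every
closed point. Its formal group is realized by an even periodic $E_\infty$ ring
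with an action of $\kk^\times\rtimes\mathrm{Gal}(\kk/\F_p)$. The homotopy fixed
point spectrum $T$ has
\[
T_*=\Z_{(p)}[v_1,\ldots,v_{n-1},v_n^{\pm1}]^\wedge_{(p,v_1)}.
\]
\end{thm}

By \cite[Theorem E]{Lau}, the Cartier module of the formal group can be read off
from the covariant display given in \cite[\S6]{Law:displays}. It has one generator
$\gamma$, with
\[
F\gamma=[u_1]\gamma+V[u_2]\gamma+\cdots+V^{n-2}[u_{n-1}]\gamma+V^{n-1}\gamma.
\]
This is Hazewinkel's law with $v_i=u_i$ for $i<n$, $v_n=1$ and $v_k=0$ for $k>n$.
So $T$ has a $p$-typical orientation with the standard formal group law.
Completion at the origin gives an $E_\infty$ map $T\to E_n$, and
$L_{K(n)}T=\hat{E(n)}$.

Put $T_1=L_{K(1)}T$ and $S=\pi_0T_1$, so that
$\pi_*T_1=T_*[v_1^{-1}]^\wedge_p=S[v_1^{\pm1}]$. The inclusion $S\subset\hat S$
commutes with $\psi$. Let
\[
z_i=v_i/v_1^{m_i}\qquad(2\leq i\leq n).
\]
Consider monomials $z^b=z_2^{b_2}\cdots z_n^{b_n}$ with $b_i\geq0$ for $i<n$ and
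$b_n\in\Z$. The \emph{order} of $z^b$ is its exponent of $v_1$, namely
$-\sum b_im_i$. The elements of $S$ are the series $\sum c_bz^b$ over $\Z_p$
which, modulo each power of $p$, have finitely many terms of order below any given
bound. Let $\Fil^N\subset S$ consist of the series whose terms all have order at
least $N$. Then $T_{j|v_1|}=v_1^j\Fil^{-j}$.

The $z_i$ form a $p$-basis of $S/p$, so $\Omega^1_{S/p}$ is free on the $dz_i$. It
has a Frobenius-linear endomorphism
\begin{equation}\label{eq:psi1}
\psi_1(df)=p^{-1}d\psi(f)=f^{p-1}df+d\delta(f).
\end{equation}
We define $\psi_1$ over $\hat S/p$ in the same way, and call such an operator
\emph{invertible} if its matrix is.

Let $M$ be the contravariant Dieudonn\'e module of $\G$ over $R$, with connection
$\nabla$ and Hodge line $\omega$~\cite{BBM}. Let $e$ be the generator of $\omega$
given by the coordinate; the Hasse invariant is then $u_1$. Put
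$N=M/(\omega+pM)$. Frobenius induces a Frobenius-linear operator $\Phi$ on $N$,
which is invertible on the ordinary locus $u_1\neq0$. Let
$\kappa\in N\otimes\Omega^1_{R/p}$ be the Kodaira--Spencer class, that is, the
class of $\nabla e$. The next calculation goes back to Dwork and
Katz~\cite{Katz:Dwork}.

\begin{lem}\label{lem:KS}
Over $\hat S/p$ we have $\kappa=u_1(\Phi\otimes\psi_1)\kappa$.
\end{lem}
\begin{proof}
The isogeny $\varphi\colon\G\to\psi^*\G$ induces a horizontal map
$\varphi^*\colon\psi^*M\to M$ over $\hat S$. It preserves the Hodge lines and
reduces to Frobenius modulo $p$. Write $\varphi^*e=ce$. The dual isogeny lifts
Verschiebung, so $ch=p$ for some $h\equiv u_1\bmod p$. Applying $\nabla$ to
$\varphi^*e=ce$ gives
\[
c\,\nabla e\equiv(\varphi^*\otimes d\psi)\nabla e\pmod\omega.
\]
Divide by $c$ and reduce modulo $p$.
\end{proof}

\begin{cor}\label{cor:invertible}
The operator $\psi_1$ on $\Omega^1_{S/p}$ is invertible.
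\end{cor}
\begin{proof}
Since $\G$ is universal at each closed point, $\det\kappa$ is a unit of $R/p$.
Lemma~\ref{lem:KS} gives
$\det\kappa=u_1^{n-1}\det\Phi\,\det\psi_1\,(\det\kappa)^p$, so $\det\psi_1$ is a
unit of $(R/p)[u_1^{-1}]$. This ring is finite \'etale and faithfully flat over
$S/p$, being obtained by adjoining $\kk$ and the $m_n$-th root $u_1^{-1}$ of $z_n$.
\end{proof}

We need more precise information at height two. Let $G$ be the universal
deformation over $\Z_p[[u]]$ of the Honda law over $\F_p$. Its subgroups of order
$p$ are classified by a local ring $R_1$, which is free of rank $p+1$ via a map
$s\colon\Z_p[[u]]\to R_1$~\cite{Str}. The quotient is classified by a second map
$t$. Let $\alpha\in R_1$ be the derivative at zero of the isogeny $s^*G\to t^*G$.
The dual isogeny defines an involution $w$ of $R_1$ with $ws=t$. Put
$\alpha'=w(\alpha)$.

\begin{lem}\label{lem:R1}
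We have $R_1=\Z_p[[\alpha,\alpha']]/(\alpha\alpha'-p)$, and
\[
s(u)\equiv\alpha',\ \ t(u)\equiv\alpha'^p\pmod\alpha,\qquad
s(u)\equiv\alpha^p,\ \ t(u)\equiv\alpha\pmod{\alpha'}.
\]
\end{lem}
\begin{proof}
The composite of the isogeny and its dual is $[p]$, so $\alpha\alpha'=p$. An
isogeny of degree $p$ has derivative zero exactly when its kernel is that of
Frobenius. Hence $R_1/\alpha=\F_p[[u]]$. In this ring $t(u)=u^p$, and the
derivative $\alpha'$ of Verschiebung is $u$. Applying $w$ gives the other
congruences. Finally, $\alpha$ and $\alpha'$ generate the maximal ideal, and a
surjection from a two-dimensional domain onto $R_1$ is an isomorphism.
\end{proof}

When $n=2$ we write $z=z_2$ and $x=z^{-1}=u^{p+1}$, so that $S=\Z_p((x))^\wedge_p$.
Define
\[
\nu\Bigl(\sum a_jx^j\Bigr)=\inf_j\,(2\operatorname{ord}_pa_j+j).
\]
This is a valuation on the subring where it is not $-\infty$.

\begin{prop}\label{prop:estimate}
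For $n=2$ there is a unit $c\in\Z_p^\times$ with $\nu(\delta(z)-cz^{p+1})\geq-p$.
\end{prop}
\begin{proof}
Extend $\nu$ to series in $u$ by $\nu(u)=1/(p+1)$. It is non-negative on the
complete local ring $\mathcal O=\Z_p[[u,p/u^2]]$, and positive on its maximal
ideal. By Lemma~\ref{lem:R1}, $R_1=\Z_p[[u]][\alpha]/(f)$, where $f$ is monic,
$f(A)\equiv A^{p+1}-uA\bmod p$, and $f(0)$ is $p$ times a unit. The polynomial
$p^{-1}f(pY/u)$ has coefficients in $\mathcal O$. Its constant and linear
coefficients are units, and the others lie in the maximal ideal. By Hensel's lemma
it has a root $Y\in\mathcal O^\times$.

The resulting map $R_1\to\mathcal O\subset\hat S$ sends $\alpha$ to $pY/u$, so it
classifies the subgroup that lifts the kernel of Frobenius. By
Lemma~\ref{lem:R1}, $t(u)-s(u)^p$ is $\alpha$ times a unit. Hence
$\psi(u)=u^p(1+pz\varepsilon)$ with $\varepsilon\in\mathcal O^\times$, and
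\[
\psi(z)=z^p(1+pz\varepsilon)^{-(p+1)}.
\]
Since $\nu(pz)=1$ and $\nu$ is integer valued on $S$, the claim follows.
\end{proof}

\section{Algebraization of Frobenius lifts}\label{sec:algebraize}

The divided derivatives $\partial^{[b]}$ with respect to $z=(z_2,\ldots,z_n)$
preserve every $\Fil^N$. If $\xi$ is a tuple of elements of $\Fil^1$, the
substitution
\[
f\longmapsto f(z+\xi)=\sum_b(\partial^{[b]}f)\,\xi^b
\]
is therefore an automorphism of $S$ preserving the filtration. We call $z+\xi$ a
\emph{coordinate system}. The ring $S$ has the same description by series in every
coordinate system.

Let $\sigma$ be the Frobenius lift $f(z)\mapsto f(z^p)$, and put
$\theta=\delta(z)$. Then
\begin{equation}\label{eq:taylor}
\psi(f)=\sum_b\sigma(\partial^{[b]}f)\,(p\theta)^b.
\end{equation}
Indeed, both sides are Frobenius lifts with the same values on the $z_i$. If they
agree modulo $p^k$, their difference divided by $p^k$ is a derivation modulo $p$
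that vanishes on a $p$-basis, so they agree modulo $p^{k+1}$. We also use the
identity
\begin{equation}\label{eq:sum}
\delta(f+g)=\delta(f)+\delta(g)-\sum_{j=1}^{p-1}\frac1p\binom pj f^{p-j}g^j.
\end{equation}
By these formulas $\delta$ is continuous for the filtration modulo each power
of~$p$.

\begin{lem}\label{lem:determinacy}
Given $k,M\geq1$, there is an $N$ with the following property. For every tuple
$\Theta$ in $S$ that is congruent to $\theta$ modulo $\Fil^N+p^kS$, there is a
tuple $\xi$ in $\Fil^M$ such that
\[
\delta(z+\xi)\equiv\Theta(z+\xi)\pmod{p^k}.
\]
\end{lem}
\begin{proof}
In this proof, an element has order at least $r$ if it lies in $\Fil^r+p^kS$. The
matrix
\[
J=\diag(z_i^{p-1})+\partial\theta/\partial z
\]
is invertible over $S$ by Corollary~\ref{cor:invertible}. Choose $C\geq1$ so that
the $\theta_i$, the entries of $J^{-1}$, and the $z_i^j$ with $0\leq j\leq p$ have
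order at least $-C$. By \eqref{eq:taylor} we can also arrange that $\delta(f)$ has
order at least $pr-C$ whenever $f\in\Fil^r$. Take $N=\max(3C+1,M+C)$, and put
\[
D(\xi)=\delta(z+\xi)-\Theta(z+\xi).
\]

Suppose that $\xi$ lies in $\Fil^{N-C}$ and that $D(\xi)$ has order at least
$r\geq N$. This holds for $\xi=0$ and $r=N$. Choose $\zeta$ in $\Fil^{r-C}$ with
$J\zeta\equiv D(\xi)\bmod p^k$. By \eqref{eq:sum} and Taylor's formula, the
difference
\[
D(\xi+\zeta)-D(\xi)+J\zeta
\]
is a sum of terms of the following kinds.
\begin{itemize}
\item The term $\delta(\zeta)$ and the terms at least quadratic in $\zeta$. These
have order at least $2(r-C)-C$.
\item Terms involving both $\xi$ and $\zeta$. These have order at least
$(N-C)+(r-C)-C$.
\item The term $(\partial(\theta-\Theta)/\partial z)\,\zeta$, of order at least
$N+r-C$.
\end{itemize}
Each bound is at least $r+1$, so $D(\xi+\zeta)$ has order at least $r+1$. The sum
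of the successive corrections converges in $\Fil^{N-C}\subset\Fil^M$ to a solution.
\end{proof}

\begin{thm}\label{thm:algebraize}
For every $N_0\geq1$ there is a coordinate system $z'\equiv z\bmod\Fil^{N_0}$ such
that the subring $\Z_p\langle z_2',\ldots,z_{n-1}',z_n'^{\pm1}\rangle$ of $S$ is
closed under $\delta$.
\end{thm}
\begin{proof}
We construct coordinate systems $z^{(k)}$ and tuples $\Theta^{(k)}$ of finite sums
of monomials with
\[
\delta(z^{(k)})\equiv\Theta^{(k)}(z^{(k)})\pmod{p^k},
\]
starting from $z^{(0)}=z$ and $\Theta^{(0)}=0$. Write
$\delta(z^{(k)})=(\Theta^{(k)}+p^k\rho)(z^{(k)})$. Apply
Lemma~\ref{lem:determinacy} in the coordinates $z^{(k)}$, with $k+1$ in place of
$k$ and with $M=N_0+k$. For the resulting $N$, choose a tuple $\rho'$ of finite
sums congruent to $\rho$ modulo $\Fil^N+pS$, and put
$\Theta^{(k+1)}=\Theta^{(k)}+p^k\rho'$. The lemma supplies
$z^{(k+1)}\equiv z^{(k)}\bmod\Fil^{N_0+k}$.

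The $z^{(k)}$ converge in the filtration to a coordinate system $z'$, and the
$\Theta^{(k)}$ converge $p$-adically to some $\Theta$. For $l\geq k$ we have
$\delta(z^{(l)})\equiv\Theta^{(k)}(z^{(l)})\bmod p^k$. By continuity the same
congruence holds for $z'$, so $\delta(z')=\Theta(z')$ lies in the stated subring.
As $\psi(z_n')\equiv z_n'^p\bmod p$ is a unit there, the subring is closed under
$\psi$, and hence under $\delta$.
\end{proof}

At height two we can avoid negative powers altogether. This solves the algebraic
problem posed in~\cite{LN}.

\begin{thm}\label{thm:algebraize2}
For $n=2$ there is a coordinate $z'\in z+x^{p+1}\Z_p[[x]]$ such that
$\Z_p\langle z'\rangle$ is closed under~$\delta$.
\end{thm}
\begin{proof}
Write $\delta(z)=\theta(z)$, and let $\theta_-\in x\Z_p[[x]]$ be the part of
$\theta$ involving negative powers of $z$. Let $r\geq1$, and let
$\zeta\in x^{p+1}\Z_p[[x]]$ satisfy $\nu(\zeta)\geq p+r$. Define the series
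$\tilde\theta$ by $\delta(z+\zeta)=\tilde\theta(z+\zeta)$. We claim that
\begin{equation}\label{eq:step}
\nu\bigl(\tilde\theta-\theta+(p+1)c\,z^p\zeta\bigr)\geq r+1.
\end{equation}
By Proposition~\ref{prop:estimate}, $\psi(x)=x^p(1+\epsilon)$ with
$\nu(\epsilon)>0$. Hence both $\psi(\zeta)$ and $\zeta^p$ have valuation at least
$\nu(\zeta)+p^2-1$. This gives $\nu(\delta(\zeta))\geq p+r+p^2-3\geq r+1$. The
other new terms in \eqref{eq:sum} have valuation at least
$\nu(z^{p-1}\zeta)\geq r+1$. Thus $\tilde\theta(z+\zeta)$ and $\theta(z)$ agree up
to valuation $r+1$. Now substitute the inverse of $z\mapsto z+\zeta$, which is
$z-\zeta$ up to valuation $2(p+r)+1$. Taylor's formula and the estimate
$\nu(\theta'-(p+1)cz^p)\geq1-p$ give \eqref{eq:step}.

By \eqref{eq:step}, the new coordinate satisfies Proposition~\ref{prop:estimate}
with the same $c$. The change of coordinate affects neither $\nu$ nor the ideal
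$x^{p+1}\Z_p[[x]]$, so the step can be repeated.

Initially $\nu(\theta_-)\geq1$. If $\nu(\theta_-)\geq r$, take
$\zeta=x^p\theta_-/((p+1)c)$. Then \eqref{eq:step} gives
$\nu(\tilde\theta_-)\geq r+1$. The successive corrections converge
$(p,x)$-adically, and give a coordinate $z'$ that differs from the $r$-th one by a
term of valuation at least $p+r$. By \eqref{eq:step} again, the negative part of
the series for $\delta(z')$ has valuation at least $r$ for every $r$. It is
therefore zero, and $\delta(z')\in\Z_p\langle z'\rangle$.
\end{proof}

\section{Applications to $E_\infty$ structures on $E(n)$ and $\BP2$}\label{sec:glue}

We treat two cases together. In the \emph{periodic case}, $B\subset S$ is the
subring of Theorem~\ref{thm:algebraize} for $N_0=1+m_3+\cdots+m_n$. In the
\emph{connective case}, $n=2$, $N_0=1$, and $B$ is the subring of
Theorem~\ref{thm:algebraize2}. In both cases $S=B+\Fil^1$.

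A bar denotes reduction modulo $p$. Put $\bar B_*=\bar B[v_1^{\pm1}]$ and
$\bar S_*=\bar S[v_1^{\pm1}]$, and let $w_i=v_1^{m_i}z_i'\in T_*$. Inside
$\bar S_*$, the intersection $\bar A_*=\bar B_*\cap\bar T_*$ is
\[
\F_p[v_1,w_2,\ldots,w_{n-1},w_n^{\pm1}]\qquad\text{or}\qquad\F_p[v_1,w_2],
\]
respectively.

\begin{lem}\label{lem:orient}
There is a $p$-typical orientation of $T$ whose formal group law modulo $p$ is
defined over $\bar A_*$, and for which the $i$-th Hazewinkel generator reduces to
$w_i$ for $2\leq i\leq n$.
\end{lem}
\begin{proof}
A change of orientation is given by elements $t_k\in T_*$, which we only need to
choose modulo $p$. By Ravenel's formula for the right unit~\cite[\S4.3]{Rav}, the
new generators are
\[
v_{k+1}+v_1t_k^p-v_1^{p^k}t_k+c_k\pmod p.
\]
Here $c_k$ is a polynomial in the $v_i$ and in $t_1,\ldots,t_{k-1}$ which lies in
the ideal $(t_1,\ldots,t_{k-1})$. With $t_k=v_1^{m_k}\tau_k$, the two middle terms
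become $v_1^{m_{k+1}}(\tau_k^p-\tau_k)$. For $M\geq1$ and $b\in\bar\Fil{}^M$, the
equation $\tau^p-\tau=b$ has the solution $\tau=-(b+b^p+\cdots)$ in
$\bar\Fil{}^M$.

For $k<n$ take $b=(w_{k+1}-v_{k+1}-c_k)/v_1^{m_{k+1}}$. By induction $b$ has order
at least $N_0-m_3-\cdots-m_{k+1}\geq1$. For $k\geq n$, use $S=B+\Fil^1$ to choose
$b\in\bar\Fil{}^1$ so that the new generator lies in $\bar B_*$. It lies in
$\bar T_*$ automatically.
\end{proof}

From now on $T$ has this orientation, and $G'$ is the resulting law over
$\bar A_*$.

\begin{prop}\label{prop:K1}
There is a map $Y\to T_1$ of $K(1)$-local $E_\infty$ rings which induces the
inclusion $\bar B_*\subset\bar S_*$ on mod $p$ homotopy. Any $p$-typical
orientation of $Y$ differs from that of $T$ by a strict isomorphism whose reduction
modulo $p$ is defined over $\bar B_*$.
\end{prop}
\begin{proof}
All smash products and colimits in this proof are $K(1)$-localized. Let
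$\K=E(1)^\wedge_p$. The group $\Gamma=1+p\Z_p$ acts on $\K$ by Adams operations,
through $E_\infty$ maps.

We first realize $B$. Let $P$ be the free $E_\infty$ ring on classes
$z_2',\ldots,z_n'$ of degree zero, with $z_n'$ inverted in the periodic case. As
$\pi_0P$ is derived $p$-complete, it receives a ring map from $B$. Let
$\Theta_i\in B$ be the value of $\delta$ on $z_i'\in S$. Form $Y_0$ from $P$ by
attaching $E_\infty$ cells that kill the classes $r_i=\delta(z_i')-\Theta_i$. These
vanish in $S$, so there is an $E_\infty$ map $Y_0\to T_1$. By \eqref{eq:sum} and
induction, $\delta^j(r_i)$ is $\delta^{j+1}(z_i')$ plus a function of the
$\delta^l(z')$ with $l\leq j$. So $\pi_0(\K\wedge P)$ is the completed polynomial
algebra over $B$ on the $\delta^j(r_i)$. It follows that
$\pi_*(\K\wedge Y_0)=\K_*\otimes_{\Z_p}B$.

Next we twist $Y_0$ so that it carries the formal group $G'$. The ring
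\[
\bar V_*=\bar B_*\otimes_{BP_*}BP_*BP\otimes_{BP_*}\K_*
\]
classifies strict isomorphisms between $G'$ and the law of $\K$. Both have height
one, so $\bar V_0$ is a $\Gamma$-torsor over $\bar B$: it is a union of finite
Galois extensions whose groups are the finite quotients of $\Gamma$. By Landweber
exactness,
\[
\pi_*(\K\wedge T_1)/p=\bar S_*\otimes_{\bar B_*}\bar V_*,
\]
and the Adams operations induce the Galois action. The finite layers of $\bar V_0$
lift uniquely to finite \'etale $B$-algebras, and these map equivariantly to
$\pi_0(\K\wedge T_1)$. They lift in turn to \'etale $\K\wedge Y_0$-algebras, whose
colimit we call $X$.

Let $\Gamma^0\subset\Gamma$ be the discrete dense subgroup generated by $1+p$, or
by $5$ and $-1$ if $p=2$. The spaces of maps out of \'etale algebras are discrete.
Hence the action of $\Gamma^0$ on $\K\wedge Y_0$ and the Galois action on
$\bar V_0$ determine an action on $X$, together with an equivariant $E_\infty$ map
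\[
X\longrightarrow\K\wedge T_1.
\]
On mod $p$ homotopy this is the inclusion of $\bar V_*$.

Put $Y=X^{h\Gamma^0}$. On discrete $\F_p[\Gamma]$-modules, the cohomology of
$\Gamma^0$ is the continuous cohomology of $\Gamma$. By Galois descent, the mod $p$
homotopy fixed point spectral sequences for $X$ and $\K\wedge T_1$ are concentrated
on the zero line. They give $\pi_*(Y/p)=\bar B_*$ and
$(\K\wedge T_1)^{h\Gamma^0}\simeq T_1$. This provides the map $Y\to T_1$.

Finally, compare a given orientation of $Y$, and that of $T$, with the orientation
of $\K$. Modulo $p$ both comparisons are defined over $\bar V_*$: the first because
$X$ is an algebra over $Y$ and over $\K$, and the second by the definition of
$\bar V_*$. So the strict isomorphism in the statement is defined over
$\bar V_*\cap\bar S_*=\bar B_*$.
\end{proof}

We can now prove Theorem A(a) and the first half of Theorem B.

\begin{thm}\label{thm:exist}
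There are $2^{\aleph_0}$ inequivalent $E_\infty$ forms of $E(n)$ with
$K(n)$-localization $\hat{E(n)}$. There is an $E_\infty$ form of $\BP2$.
\end{thm}
\begin{proof}
Let $E'$ be the $E_\infty$ ring $T\times_{T_1}Y$ in the periodic case, and its
connective cover in the connective case. The map
$\bar T_*\oplus\bar B_*\to\bar S_*$ has kernel $\bar A_*$. It is onto in all
degrees in the periodic case, and in non-negative degrees in the connective case.
By the Mayer--Vietoris sequence, $E'_*$ is even, $p$-complete and torsion-free,
with $E'_*/p=\bar A_*$.

Choose a $p$-typical orientation of $E'$. The strict isomorphism from its law to
$G'$ is defined over $\bar T_*$, and also over $\bar B_*$ by
Proposition~\ref{prop:K1}. So it is defined over $\bar A_*$. Lifting its
coefficients $t_k$ to $E'_*$, we obtain an orientation whose law reduces to $G'$.
Let $v_i'\in E'_*$ be the Hazewinkel generators for this orientation. They reduce
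to $v_1,w_2,\ldots,w_n$ for $i\leq n$. Thus $E'_*$ is the $p$-completion of its
subring
\[
A_*=\Z_{(p)}[v_1',\ldots,v_{n-1}',v_n'^{\pm1}]\qquad\text{or}\qquad
A_*=\Z_{(p)}[v_1',v_2'].
\]

The ring $A_*\otimes\Q$ is realized by a free rational $E_\infty$ ring, with one
generator inverted in the periodic case. This maps to $E'_\Q$. Let $E$ be its
pullback along $E'\to E'_\Q$. Since $E'_*\otimes\Q=E'_*+A_*\otimes\Q$ and
$E'_*\cap(A_*\otimes\Q)=A_*$, we have $E_*=A_*$.

Take any $p$-typical orientation of $E$, and compare it with the chosen one on
$E'$. The coefficients $t_1,\ldots,t_n\in E'_*$ of the comparison are rational
polynomials in the first $n$ generators for the two orientations, so they lie in
$A_*$. Using them to change the orientation of $E$, we obtain $BP\to E$ with
$v_i\mapsto v_i'$ for $i\leq n$. Hence $E$ is a form. In the periodic case $E\to T$
is a $K(n)$-equivalence, because $E\to E'$ is a $p$-adic equivalence and the fibre
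of $E'\to T$ is $K(1)$-local.

It remains to vary the construction. For $\lambda\in1+p\Z_p$, changing the
orientation of $E'$ by $t_n=(\lambda-1)v_n'/p$ fixes $v_1',\ldots,v_{n-1}'$ and
multiplies $v_n'$ by $\lambda$. This gives a form $E^\lambda$. Put
$y_i=v_i'/v_1'^{m_i}$, and expand $\psi(y_n)\in\pi_0L_{K(1)}E'$ in the $y_i$. The
coefficient of $y_n^p$ is a unit, and the change multiplies it by $\lambda^{1-p}$.
So $\lambda$ is determined by the $E_\infty$ ring $E^\lambda$ together with its
$n$ generators. The homotopy ring is countable, so each equivalence class contains
only countably many of the $E^\lambda$.
\end{proof}

\section{The standard product on $E(n)$}\label{sec:standard}

For the standard law, Lemma~\ref{lem:KS} can be made explicit. This proves
Theorem A(b).

\begin{thm}
For $n\geq2$, the standard product on $E(n)$ does not refine to an $E_\infty$
structure, for either the Hazewinkel or the Araki generators.
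\end{thm}
\begin{proof}
Suppose that it does. The $E_\infty$ structure on $\hat{E(n)}$ is
unique~\cite{BR}, so there is an $E_\infty$ map $E(n)\to E_n$. The two sets of
generators agree modulo $p$. In both cases, therefore, $\pi_0L_{K(1)}E(n)$ is a
subring of $\hat S$ that is closed under $\delta$ and reduces to
$\F_p[z_2,\ldots,z_{n-1},z_n^{\pm1}]$. Write $\psi_1(du_i)=\sum_jJ_{ij}\,du_j$. By
\eqref{eq:psi1}, the entries of $J$ are rational functions of
$u_1,\ldots,u_{n-1}$. We show that this is impossible.

Over $W[[u_1,\ldots,u_{n-1}]]$, the Dieudonn\'e module is the module of
quasi-logarithms modulo integral series~\cite{Katz:Jacobi,GrH}. The connection
differentiates coefficients. Frobenius is $Fg(X)=g^\sigma(X^p)$, where now
$\sigma(u_i)=u_i^p$. The Hodge line is spanned by the logarithm $\ell$, which
satisfies Hazewinkel's functional equation
\[
\ell=X+\sum_{i=1}^nu_ie_i,\qquad e_i=p^{-1}F^i\ell,\qquad u_n=1.
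\]
The classes $e_1,\ldots,e_{n-1}$ form a basis of $N$. In $N$ we have
$\Phi e_i=e_{i+1}$ and $e_n=-\sum_{i<n}u_ie_i$.

Write $\kappa=\sum\kappa_j\,du_j$, so that $\kappa_j$ is the class of
$\partial_j\ell$. We have
$\partial_je_i=p^{i-1}u_j^{p^i-1}F^i(\partial_j\ell)$. Differentiating the
functional equation therefore gives
\begin{equation}\label{eq:AS}
\kappa_j=e_j+u_1u_j^{p-1}\Phi\kappa_j.
\end{equation}
Let $K$ and $K'$ be the matrices with columns $\kappa_j$ and $\Phi\kappa_j$, and
let $D=\diag(u_1u_j^{p-1})$. Then \eqref{eq:AS} says $K=1+K'D$, and
Lemma~\ref{lem:KS} says $K=u_1K'J$. Hence $K(1-u_1^{-1}J^{-1}D)=1$, and the entries
of $K$ are rational functions.

The matrix of $\Phi$ is polynomial with determinant $\pm u_1$. So \eqref{eq:AS}
expresses the $p$-th powers of the entries of $\kappa_1$ as polynomials of degree
one in those entries, over $\kk[u_1^{\pm1},u_2,\ldots,u_{n-1}]$. The entries are
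thus integral over this ring, and being rational they belong to it. They are also
power series, so they are polynomials. Now set $u_2=\cdots=u_{n-1}=0$. Then
\[
\kappa_1=\sum_{k\geq0}(u_1^p\Phi)^ke_1.
\]
Each term is a basis vector times $\pm u_1^d$, and the exponents $d$ strictly
increase. This is not a polynomial.
\end{proof}

\section{The case of $\BP3$ at odd primes}\label{sec:BP3}

In this section $p$ is odd. The obstruction is a relation between power operations
at the height two point $v_1=v_3=0$. We begin with the algebra. Write $g^\sigma$
for the series obtained from $g$ by raising its coefficients to the $p$-th power.

\begin{lem}\label{lem:nosolution}
Let $g,Q\in\bar\F_p[[y,\alpha]]$, and put $V=y^p+\alpha Q$ and
$H=\partial Q/\partial y$. Suppose that $g(y,0)=H(y,0)=cy^p$ with $c\neq0$, and
that $\alpha y^{p-1}$ has non-zero coefficient in $g$. Then the equation
\begin{equation}\label{eq:key}
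g^\sigma(V,\alpha)=g(y,\alpha^p)\,H^{p-1}
\end{equation}
cannot hold.
\end{lem}
\begin{proof}
Suppose that it holds. Let $g_1(y)$ and $H_1(y)$ be the coefficients of $\alpha$ in
$g$ and $H$. Comparing coefficients of $\alpha$ in \eqref{eq:key} gives
\[
g_1^\sigma(y^p)=-c^{p-1}y^{p(p-1)}H_1(y).
\]
Since $y^{p-1}$ occurs in $g_1$, we get $H_1(0)\neq0$. So $H=0$ is a smooth formal
curve $Z$ with parameter $y$, on which $\alpha$ vanishes to order $p$.

By the degree of a curve we mean its degree over the $\alpha$-line. The map
$\pi=(V,\alpha)$ of the formal plane is finite of degree $p$. Let $C_1$ and $C_0$
be the divisors of $g^\sigma(y,\alpha)$ and $g(y,\alpha^p)$, both of degree $p$.
Then \eqref{eq:key} reads
\[
\pi^*C_1=C_0+(p-1)Z.
\]
The image $C=\pi(Z)$ is a component of $C_1$, and has degree $1$ or $p$.

Suppose that it has degree $p$. Then $C=C_1$, with normalization $Z$. On $Z$ both
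$V$ and $\alpha$ vanish to order at least $p$. So $g^\sigma$ is irreducible of
multiplicity $p$, and its leading form is the $p$-th power of a linear form. Such a
form has no term $\alpha y^{p-1}$, a contradiction.

Thus $C$ has degree one. The divisor $\pi^*C$ has degree $p$ and contains $Z$, so
it equals $Z$. Moreover $Z$ is not a component of $C_0$, since otherwise the two
would be equal, whereas $g(y,\alpha^p)$ has no linear term. It follows that
$C_1=(p-1)C+C'$, where $C'$ has degree one and $\pi^*C'=C_0$.

The factorization of $g^\sigma$ gives one of $g(y,\alpha^p)$, so $C_0$ has a
component $y=\gamma(\alpha)$ of multiplicity at least $p-1\geq2$. If $C'$ is
$y=\gamma'(\alpha)$, this says that $(y-\gamma)^2$ divides $V-\gamma'$. Hence
$y-\gamma$ divides $\partial V/\partial y=\alpha H$. This is impossible, as $H$ is
irreducible of degree $p$.
\end{proof}

Suppose now that $E$ is the $p$-completion of an $E_\infty$ form of $\BP3$. Let
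$\mathbf E$ be the Lubin--Tate spectrum of the Honda law of height two over $\F_p$,
with $\mathbf E_*=\Z_p[[u]][\beta^{\pm1}]$, and put
\[
A=\pi_0L_{K(2)}(\mathbf E\wedge E),\qquad y=v_3/\beta^{p^3-1}\in A.
\]
Here and below the $v_i$ come from $E$. As $v_2^{-1}E$ is Landweber exact, $A$ is
the completion at $\m=(p,u)$ of a flat $\Z_p[[u]]$-algebra. Modulo $\m$ we have
$v_1=0$ and $v_2=\beta^{p^2-1}$. The ring $A/\m$ classifies strict isomorphisms
between two laws of height two over $\F_p[y]$, so it is a union of finite \'etale
extensions of $\F_p[y]$.

By \cite[Theorems A and B]{Rezk}, isogenies that deform powers of Frobenius act
functorially on $A$, and Frobenius itself acts by Frobenius. In the notation of
Lemma~\ref{lem:R1}, this gives a ring map
\[
P\colon A\longrightarrow A_1=A\otimes_sR_1,\qquad P(u)=t(u),\qquad
P(f)\equiv f^p\pmod\alpha.
\]
Extend $P$ to an endomorphism of $A_1$ by letting it act on $R_1$ through $w$. The
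composite of the isogeny and its dual is $[p]$, which is defined over $\Z_p[[u]]$.
Hence $P(P(A))\subset A$.

Choose an $\bar\F_p$-point of $A/\m$ above $y=0$. By \'etaleness it lifts to a map
$A\to O=W(\bar\F_p)[[u,y]]$, and $P$ extends to a continuous endomorphism of
\[
O_1=O\otimes_sR_1=W(\bar\F_p)[[y,\alpha,\alpha']]/(\alpha\alpha'-p).
\]
This acts on Witt vectors by Frobenius and interchanges $\alpha$ and $\alpha'$.
Write $P(y)=y^p+\alpha Q$.

\begin{lem}\label{lem:derivative}
We have $\partial Q/\partial y\equiv cy^p\bmod(\alpha,\alpha')$ for some $c\neq0$.
\end{lem}
\begin{proof}
Let $\xi$ be the Euler class on $BC_p$ for the $p$-typical orientation of $E$, and
put $a=\xi^{p-1}$. The total power operation of $E$, taken modulo transfers, is
invariant under $\F_p^\times$. So it gives a ring map
\[
P_E\colon E_*\longrightarrow E_*[[a]]/([p](\xi)/\xi)
\]
that multiplies degrees by $p$ and is the $p$-th power modulo $a$. Modulo
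$(v_1,a^2)$ the target is $\F_p[v_2,v_3][a]/(a^2)$. In this quotient, degrees force
\[
P_E(v_1)=c_0av_2,\qquad P_E(v_2)=v_2^p+c_1av_3,\qquad
P_E(v_3)=v_3^p+c_2av_2^{p^2+1},
\]
with $c_i\in\F_p$.

The power operation on the coordinate $X$ is a homomorphism $f$ from the law of $E$
to its image under $P_E$. It satisfies $f\equiv X^p\bmod a$, and $f'(0)=-a$ is the
Euler class of the reduced regular representation. Reduce the identity
$f\circ[p]=[p]\circ f$ modulo $(v_1,v_2,a^2)$. The coefficient of $X^{p^3}$ is
$-av_3$ on the left and $P_E(v_2)$ on the right. Thus $c_1=-1$.

In $A_1/(\alpha^2,\alpha')=(A/\m)[\alpha]/(\alpha^2)$, write
$P(b)=b^p+\alpha D(b)$ for $b\in A$. Then $D$ is additive and
$D(bb')=b^pD(b')+b'^pD(b)$. Also $D(u)=1$, so $D(\m A)$ consists of $p$-th powers.
In this ring $a=c\alpha\beta^{1-p}$ for some $c\in\F_p^\times$, because the Euler
classes for $E$ and $\mathbf E$ agree to first order.

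The element $Y=v_3^{p+1}/v_2^{p^2+p+1}$ comes from $\pi_0L_{K(2)}E$, so $P(Y)$ is
computed by $P_E$. As $Y\equiv y^{p+1}\bmod\m$, the formulas above give
\[
D(Y)=c\,(y^{p^2+p+1}+c_2y^{p^2}).
\]
On the other hand, $D(Y)$ is $D(y^{p+1})=y^{p^2}D(y)$ plus a $p$-th power.
Differentiating with respect to $y$ gives $\partial D(y)/\partial y=cy^p$. Finally,
$D(y)$ is the reduction of $Q$.
\end{proof}

\begin{thm}
For odd $p$ there is no $E_\infty$ form of $\BP3$.
\end{thm}
\begin{proof}
With the notation above, $\partial P(y)/\partial y=\alpha J$, where
$J=\alpha'y^{p-1}+\partial Q/\partial y$. By the chain rule,
\[
\partial P(P(y))/\partial y=\alpha'P(J)\cdot\alpha J=p\,J\,P(J).
\]
The left side lies in $O$, which is a direct summand of $O_1$. So
$\Delta=J\,P(J)$ lies in $O$.

Let $g(y,\alpha')$ and $H(y,\alpha)$ be the reductions of $J$ modulo $\alpha$ and
modulo $\alpha'$. Let $V$ be the reduction of $P(y)$ modulo $\alpha'$. Modulo
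$\alpha$ we have $u=\alpha'$ and $P(y)=y^p$, so the image of $\Delta$ in $O/p$ is
$g(y,u)\,H^\sigma(y^p,u)$. Modulo $\alpha'$ we have $u=\alpha^p$, so this becomes
$g(y,\alpha^p)H^p$. Reducing $J\,P(J)$ directly modulo $\alpha'$ gives instead
$H\cdot g^\sigma(V,\alpha)$. Cancelling $H$, we obtain \eqref{eq:key}.

By Lemma~\ref{lem:derivative}, $g(y,0)=H(y,0)=cy^p$. A derivative in characteristic
$p$ has no term in $y^{p-1}$, so the coefficient of $\alpha'y^{p-1}$ in $g$ is $1$.
This contradicts Lemma~\ref{lem:nosolution}.
\end{proof}

This completes the proof of Theorem B. The last paragraph of the proof of
Lemma~\ref{lem:nosolution} needs $p-1\geq2$, so the argument says nothing at $p=2$.

\section{The underlying spectrum of a form of $E(n)$}\label{sec:spectrum}

It remains to prove Theorem A(c). In this section $E$ and $E'$ are forms of $E(n)$,
for either choice of generators, whose $K(n)$-localizations are equivalent to
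$\hat{E(n)}$ as ring spectra. They therefore map to $F=E_n$, and $F_*$ is flat over
$E_*$ and $E'_*$. Let $\m=I_nF_*$, and let $\St$ be the automorphism group of the
Honda formal group over $\kk$. We use two further results.
\begin{itemize}
\item[(C)] A prime ideal of $F_0$ that is stable under an open subgroup of $\St$ is
one of $I_0,\ldots,I_n$. This is Chai's conjecture; see~\cite{OAI,Ma}.
\item[(G)] Let $h\geq1$, and take a $p$-typical law over $\bar\F_p[[t]]$ with
$v_1=\cdots=v_{h-1}=0$, $v_h=t$ and $v_{h+1}=1$. The monodromy of its generic fibre
is the full automorphism group of the formal group of height $h$. This is due to
Gross~\cite{Gross}.
\end{itemize}

\begin{lem}\label{lem:invariants}
Let $0\leq h<n$ and $\Lambda=(F_*/I_h)[v_h^{-1}]$. The only $\St$-stable graded
ideals of $\Lambda$ are $0$ and $\Lambda$. The ring of invariants is
$\kk[v_h^{\pm1}]$ if $h>0$, and $W[1/p]$ if $h=0$.
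\end{lem}
\begin{proof}
The minimal primes over a stable ideal are stable under an open subgroup, so the
first claim follows from (C). In particular, a non-zero homogeneous invariant is a
power of $v_h$ times an invariant unit $b$ of $F_*/I_h$.

An element $g\in\St$ that acts trivially on $F_0/I_{n-1}=\kk[[u_{n-1}]]$ lifts to
an automorphism of the formal group over this ring. The field $\Q_p(g)$ then embeds
in central division algebras of degrees $n$ and $n-1$, so $g\in\Z_p^\times$. Thus
$\St$ acts on $\kk((u_{n-1}))$ through an infinite group. A non-constant invariant
would give a fixed subfield of finite index, so there is none.

If $b$ had degree $d\neq0$, the image of $b^{|v_{n-1}|}v_{n-1}^{-d}$ would be such
an invariant. So every invariant unit has degree zero. For $h>0$, subtracting from
$b$ its constant term leaves an invariant non-unit of degree zero, which must
vanish. For $h=0$ we conclude that $b$ is constant modulo $p$, and by iteration that
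$b\in W$.
\end{proof}

\begin{lem}\label{lem:separated}
If $N$ is a finitely generated $F_*$-module with a semilinear action of $\St$, then
$N\otimes_{F_*}F_*E$ is $\m$-adically separated.
\end{lem}
\begin{proof}
The module $F_*E$ is flat over $F_*$. By (C), $N$ has a finite filtration whose
quotients embed in free modules over the rings $F_*/I_h$. By flatness and the
Artin--Rees lemma, separatedness passes to extensions. So it suffices to treat
$Q=F_*E/I_h$, and we may assume that $h<n$.

The ring $Q$ embeds in $Q[v_h^{-1}]$, which contains
\[
Q_0=\Lambda\otimes(E_*/I_h)[v_h^{-1}].
\]
The tensor product is over $\F_p[v_h^{\pm1}]$, or over $\Q$ if $h=0$. For $h=0$ we
have $Q[v_h^{-1}]=Q_0$. For $h>0$, the ring $Q[v_h^{-1}]$ is a union of finite
\'etale extensions of $Q_0$. Its geometric generic fibre over $\Lambda$ is the
Igusa tower of the height $h$ stratum of $E$. This tower is connected, by (G)
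applied to an arc through a point of height $h+1$. Hence $Q[v_h^{-1}]$ is a domain.
In both cases every non-zero graded ideal meets $Q_0$ non-trivially.

Suppose that the stable ideal $K=\bigcap_k\m^kQ$ is non-zero. Fix a homogeneous
basis $\{f_i\}$ of $(E_*/I_h)[v_h^{-1}]$. Choose a non-zero homogeneous element
$\sum a_i\otimes f_i$ of $K[v_h^{-1}]\cap Q_0$ with minimal support. The possible
values of one of its non-zero coefficients generate a stable ideal, so by
Lemma~\ref{lem:invariants} we may take that coefficient to be $1$. By minimality
all the $a_i$ are then invariant. The multiplication map $Q[v_h^{-1}]\to\Lambda$
kills $K$. But by Lemma~\ref{lem:invariants} it is injective on
$\Lambda^{\St}\otimes(E_*/I_h)[v_h^{-1}]$, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:extend}
Let $X$ be a finite spectrum with maps $j\colon X\to E$ and $g\colon X\to E'$. If
the composite $X\to E'\to F$ extends along $j$, then so does $g$.
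\end{prop}
\begin{proof}
For any finite spectrum $Y$, Landweber's theorem~\cite{Land} filters $E'^*(Y)$ with
quotients $E'_*/I_h$. These inject into $F_*/I_h$, so $E'^*(Y)$ injects into
$F^*(Y)$. Applied to cofibres, this proves the proposition when $E$ is replaced by
a finite spectrum.

Write $E$ as a telescope of finite spectra $X_i$. Fix $i$, let $M_l$ be the image
of $F^*(X_l)$ in $F^*(X_i)$, and put $M=\bigcap_lM_l$ and $N=F^*(X_i)/M$. The map
$X_i\to E$ defines an element
\[
f\in F^*(X_i)\otimes_{F_*}F_*E,
\]
which lies in $M_l\otimes F_*E$ for every $l$. By Chevalley's lemma, for each $k$
we have $M_l\subset M+\m^kF^*(X_i)$ when $l$ is large. So the image of $f$ in
$N\otimes F_*E$ is zero by Lemma~\ref{lem:separated}.

Write $f=\sum x_a\otimes e_a$ with $x_a\in M$. For large $l$ the $e_a$ lift to
$F_*(X_l)$, and the same formula describes the map $X_i\to X_l$. Pairing with
$F^*(X_l)$ shows that $M_l=M$.

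By the first paragraph, the image of $E'^*(X_l)$ in $E'^*(X_i)$ is the preimage of
$M_l$. So the tower $E'^*(X_l)$ is Mittag-Leffler. The images of $E'^0(E)$ and
$E'^0(X_l)$ in $E'^0(X)$ therefore agree for large $l$, and $g$ lies in the latter
by the first paragraph.
\end{proof}

\begin{thm}
The spectra $E$ and $E'$ are equivalent.
\end{thm}
\begin{proof}
We first show that a map $\varphi\colon E\to E'$ that preserves the unit is a
$K(n)$-equivalence. For a $BP_*BP$-comodule $M$, the primitives of
$BP_*E\otimes_{BP_*}M$ are $E_*\otimes_{BP_*}M$. So $\varphi$ induces a natural map
$E_*\otimes M\to E'_*\otimes M$ between exact functors. For $M=BP_*/I_n$ this is a
self-map of $\F_p[v_n^{\pm1}]$ that fixes $1$ and commutes with $v_n$, hence an
isomorphism. For $M=BP_*/I_h$ with $h>n$ both sides vanish. By Landweber's
filtration, $\varphi\wedge X$ is an equivalence for a finite spectrum $X$ of type
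$n$, as required.

Write $E$ and $E'$ as telescopes of finite spectra $X_i$ and $X_i'$, starting with
the units. Proposition~\ref{prop:extend} for $X=S^0$ gives a map
$\varphi\colon E\to E'$ that preserves the unit. We improve it by a back-and-forth
argument.

Fix $i$. Since $\varphi$ is a $K(n)$-equivalence, the map $E\to F$ extends along
$\varphi$. Proposition~\ref{prop:extend}, with the roles of $E$ and $E'$ reversed,
gives $\chi\colon E'\to E$ such that $\chi\varphi|X_i$ is the inclusion. Choose
$l\geq i$ such that $\varphi|X_i$ factors through $X_l'$. In the same way we find
$\varphi'\colon E\to E'$ such that $\varphi'\chi|X_l'$ is the inclusion. Then
$\varphi'|X_i\simeq\varphi|X_i$. Choose $i'>i$ such that $\chi|X_l'$ factors
through $X_{i'}$, and repeat with $\varphi'$ and $i'$.

The compatible restrictions assemble to a map $E\to E'$. On homotopy groups it is
injective on the image of every $\pi_*X_i$, and its image contains that of every
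$\pi_*X_l'$. It is therefore an equivalence.
\end{proof}

Applying this to the standard form and to the forms of Theorem~\ref{thm:exist}
completes the proof of Theorem A.

\end{document}
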